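\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vre}{\varepsilon}

\title[Kolmogorov property of the random Lorentz gas]{On the Kolmogorov property of the random Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Place unit balls, which may overlap, at the points of a Poisson process in $\R^d$, $d\geq 2$, and let a billiard particle move in the unbounded component of their complement. We prove that at every intensity for which this component exists, the environment seen from the particle is a Kolmogorov flow. We also treat a frozen configuration: the particle almost surely forgets its initial distribution, and the law of the environment it sees converges in probability to equilibrium. Neither recurrence nor low density is assumed, and the results extend to a class of stationary point processes.
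\end{abstract}

\maketitle

\section{Introduction}
Let $\Pi$ be a Poisson process of constant intensity in $\R^d$, $d \geq 2$, and call the closed unit balls centered at its points \emph{scatterers}. Almost surely their complement has at most one unbounded component \cite{MR}. We assume that there is one, as is the case at small intensity, and denote it by $D=D(\Pi)$. The \emph{random Lorentz gas} is the motion of a point in $D$ at unit speed, with specular reflection at the boundary. This is a flow $\Phi_t z=(x_z(t),v_z(t))$ on $M=D\times \Sp$, where $\Sp$ is the unit sphere, and it preserves the infinite Liouville measure $m$.

One obtains a probability preserving flow by keeping the particle at the origin. Let $\Omega=\{(\Pi,v): 0\in D(\Pi),\ v\in\Sp\}$. Let $\mu$ be the product of the law of $\Pi$, conditioned on $0\in D$, with the uniform measure on $\Sp$. The \emph{environment flow} on $(\Omega,\mu)$ is
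\[
T_t(\Pi,v)=(\Pi-x_z(t),\,v_z(t)),\qquad z=(0,v).
\]
We address the problem of whether this system approaches equilibrium at a fixed density of scatterers.

\begin{thm}\label{thm: K}
For every $d\geq 2$, and every intensity for which $D$ exists, the environment flow is a Kolmogorov flow. In particular it is mixing of all orders and has countable Lebesgue spectrum.
\end{thm}

Theorem \ref{thm: K} involves an average over $\Pi$. Our second result concerns a frozen configuration, in which only the initial condition is random.

\begin{thm}\label{thm: quenched}
Under the same assumptions the following hold.
\begin{enumerate}
\item For almost every $\Pi$, and any two probability densities $\varphi,\varphi'$ on $M$,
\[
\sup_f\left|\int_M f(x_z(t))\,(\varphi-\varphi')(z)\,dm(z)\right|\longrightarrow 0\qquad (t\to\infty),
\]
where $f$ ranges over all $1$-Lipschitz functions $\R^d\to[-1,1]$.
\item Let $\varphi_\Pi$ be a probability density on $M$ depending measurably on $\Pi$, and let $f$ be bounded and measurable on $\Omega$. Then, in probability,
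\[
\int_M f(\Pi-x_z(t),v_z(t))\,\varphi_\Pi(z)\,dm(z)\longrightarrow\int_\Omega f\,d\mu \qquad (t\to\infty).
\]
\end{enumerate}
\end{thm}

Both theorems come from a zero-one law, Proposition \ref{prop: tail}: given $\Pi$, the discretized trajectory has trivial tail with respect to the infinite measure $m$.

For periodic scatterers the Kolmogorov property goes back to Sinai \cite{Si70} in the plane. In higher dimensions it rests on the local ergodic theorem of Sinai and Chernov \cite{SC, KSS}, as corrected for algebraic scatterers by B\'alint, Chernov, Sz\'asz and T\'oth \cite{BCST}. See \cite{3D} for recent work on the periodic case in $\R^3$. Random planar configurations were first studied by Sinai \cite{Si79}. Lenci \cite{Le1,Le2} and Lenci and Troubetzkoy \cite{LT} obtained ergodic properties of aperiodic and random planar gases, and Canestrari and Lenci \cite{CL} have recently studied K-mixing of aperiodic gases. The closest result we know for $d\geq 3$ is that of Seri, Lenci, Degli Esposti and Cristadoro \cite{SLDC}. They treat random \emph{tubes}, which are infinite in one direction, and prove recurrence, ergodicity, and the Kolmogorov property of first return maps. They assume uniform bounds on free flights, on the number of collisions per unit time, and on neighborhoods of singularities.

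A Poisson configuration admits no such uniform bounds, and for $d \geq 3$ one does not expect first return maps to be defined almost everywhere. Work on the Poisson model has mostly concerned the limit of vanishing density; see \cite{BBS,LuT} and the survey \cite{DL}. We have not found Theorem \ref{thm: K} or \ref{thm: quenched} in the literature for any $d\geq3$, at any positive density. Our arguments are qualitative, and give no rate of mixing and no central limit theorem.

Independence of the scatterers plays a small role. In \S\ref{subsec: tempered} we define \emph{tempered} configurations by three geometric conditions, whose constants may deteriorate polynomially with the distance from the origin. The main result of the paper is the following.

\begin{thm}\label{thm: general}
Let $\Pi$ be a stationary ergodic point process in $\R^d$, $d\geq2$. Suppose that almost surely $\Pi$ is tempered and the complement of the scatterers has exactly one unbounded component. Then the conclusions of Theorems \ref{thm: K} and \ref{thm: quenched} hold.
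\end{thm}

\begin{cor}\label{cor: trapping}
Under these hypotheses, for almost every $\Pi$ and $m$-a.e.\ $z\in M$, the forward trajectory of $z$ is unbounded and $x_z(t)/t\to0$.
\end{cor}

The dynamical input is a deterministic statement, which takes the place of the local ergodic theorem.

\begin{thm}\label{thm: su}
Let $\Pi$ be tempered, let $D$ be any component of the complement of the scatterers, and let $G$ be bounded and measurable on $M=D\times\Sp$. Suppose there is a conull set $M'$ such that $G(z)=G(w)$ whenever $z,w\in M'$ and $|x_z(t)-x_w(t)|=O(t^{-2})$, either as $t\to+\infty$ or as $t\to-\infty$. Then $G$ is constant almost everywhere.
\end{thm}

To prove it, we use Hopf's argument to show that $G$, after smoothing along the flow, has bounded variation. The bound is polynomial in the radius of the region considered, and holds uniformly for all $G\circ\Phi_t$. On the other hand, a nonzero derivative would grow superpolynomially in one direction of time.

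Several ingredients come from earlier work. The linear bound on the measure of points with short stable leaves is a version of the tail bound in \cite{SC,KSS}. The growth of conormal vectors was used by Chernov and Sim\'anyi \cite{CS} to study invariant hypersurfaces. The passage from Theorem \ref{thm: su} to the zero-one law combines the Rokhlin--Sinai argument \cite{RS} with the entropy criterion of Derriennic \cite{De} and Kaimanovich and Vershik \cite{KV}.

\subsection{Outline}
In \S\ref{sec: prelims} we define tempered configurations and recall the linearized dynamics. In \S\ref{sec: leaves} we construct local stable leaves and estimate their size. In \S\ref{sec: BV} we join the future of one orbit to the past of another, and obtain the variation bound. Theorem \ref{thm: su} is proved in \S\ref{sec: su}. In \S\ref{sec: tails} we prove the zero-one law, and in \S\ref{sec: main} we deduce Theorem \ref{thm: general} and Corollary \ref{cor: trapping}. In \S\ref{sec: Poisson} we check that Poisson configurations are tempered, which gives Theorems \ref{thm: K} and \ref{thm: quenched}.

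\section{Preliminaries about dispersing billiards}\label{sec: prelims}
\subsection{Tempered configurations}\label{subsec: tempered}
Let $B_R$ be the closed ball of radius $R$ about the origin. We say that $\Pi\subset\R^d$ is \emph{tempered} if there is $A\geq2$ such that the following hold for all $R\geq2$.
\begin{enumerate}
\item[(T1)] For distinct $p,p'\in\Pi\cap B_R$, both $|p-p'|$ and $\big||p-p'|-2\big|$ are at least $R^{-A}$.
\item[(T2)] For every $y\in\R^d$, the vectors $y-p$ with $p\in\Pi$ and $|y-p|=1$ are linearly independent.
\item[(T3)] Every segment of length $A\sqrt R$ starting in $B_R$ contains a point within distance $1-1/A$ of $\Pi$.
\end{enumerate}
Until the end of \S\ref{sec: su} we fix a tempered $\Pi$ and a component $D$, and write $M_R=\{(x,v)\in M: x\in B_R\}$. The letter $C$ denotes positive constants depending only on $d$ and $A$. By (T1), at most $R^C$ scatterers meet $B_R$. By (T3), a free flight starting in $B_R$ has length at most $A\sqrt R$.

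A collision is \emph{regular} if it is not tangential and takes place on exactly one scatterer. A point is \emph{forward regular} if all its future collisions are regular, and \emph{regular} if the same is true of its past collisions as well. We use the following result of Burago, Ferleger and Kononenko \cite{BFK}. In a billiard bounded by convex walls, a point at which the walls meet with linearly independent normals has a neighborhood in which every trajectory makes boundedly many collisions before leaving. By (T2), collisions therefore cannot accumulate in finite time.

A \emph{collision vector} is a pair $\zeta=(y,v)$, where $y\in\partial D$ lies on one scatterer, with outer unit normal $\nn$, and $c=v\cdot\nn>0$. We adjoin these to $M$ as a null set. The measure $d\nu=c\,dy\,dv$ on collision vectors is the standard measure on oriented lines. It is preserved on passing to the next collision, and $dm=d\nu\,dt$ along orbits.

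\subsection{Jacobi fields}
Let $(\delta x,\delta v)$ be an infinitesimal variation of an orbit segment with regular collisions. The quantity $\delta x\cdot v$ is independent of time. The component $J$ of $\delta x$ orthogonal to $v$ is called a \emph{Jacobi field}. Between collisions, $J'=\delta v$ and $J''=0$. At a collision with outgoing velocity $v$,
\begin{equation}\label{eq: collision}
\begin{gathered}
J_+=UJ_-,\qquad J'_+=UJ'_-+\Theta J_+,\\
U=I-2\nn\nn^T,\qquad \Theta=2\left(cI-v\nn^T-\nn v^T+c^{-1}\nn\nn^T\right).
\end{gathered}
\end{equation}
Here $\Theta$ is symmetric, $\Theta v=0$, and $2c\leq\Theta\leq2/c$ on $v^\perp$. The point and the time of the collision satisfy
\begin{equation}\label{eq: point time}
|\delta y|\leq|J|/c,\qquad|\delta t|\leq|\delta x\cdot v|+|J|/c.
\end{equation}
It follows from \eqref{eq: collision} that $J\cdot J'$ is nondecreasing. Also $|J|$ is a convex function of time, whose derivative jumps by at least $2c|J|$ at a collision. Finally, the Wronskian $J\cdot\tilde J'-J'\cdot\tilde J$ of two Jacobi fields is constant.

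\begin{lem}\label{lem: expansion}
There is $a=a(A)>0$ with the following property. If an orbit has regular collisions and stays in $B_R$, $R \geq 2$, during $[0,t]$, and $J(0)\cdot J'(0)\geq0$, then $|J(t)|\geq\frac12e^{at/\sqrt R}|J(0)|$.
\end{lem}
\begin{proof}
Let $L=A\sqrt R$. A collision changes the velocity by a vector of length $2c$. The sum of the numbers $2c$ over a time interval of length $L$ is at least $1/(AL)$. Otherwise the orbit would stay at distance less than $1/A$ from a segment of length $L$, and by (T3) it would enter a scatterer. Since $|J|$ is convex and nondecreasing, its derivative after time $s+L$ is at least $|J(s)|/(AL)$. Hence $|J(s+2L)|\geq(1+1/A)|J(s)|$, and we iterate.
\end{proof}

Suppose the first $n$ collisions of $z$ are regular and occur at times $t_1<\dots<t_n$. Put $t_0=0$ and $\tau_k=t_{k+1}-t_k$, and let $F_n(z)$ be the velocity after the $n$th collision. Call $J$ \emph{$n$-stable} if $J'=0$ after this collision. Solving backward, we see that these are the fields satisfying $J'=-P(t)J$, for certain nonnegative symmetric $d\times d$ matrices $P(t)$ annihilating the velocity. The values $P_k$ and $Q_k$ of $P(t)$ just after and just before $t_k$ are given by
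\begin{equation}\label{eq: Riccati}
P_n=0,\qquad Q_k=U_k(P_k+\Theta_k)U_k,\qquad P_{k-1}=Q_k(I+\tau_{k-1}Q_k)^{-1}.
\end{equation}
In particular $\|P_k\|\leq1/\tau_k$ for $k<n$. We write $P(z)=P_0$. Between times $0$ and $t_n$, the $n$-stable fields contract $(d-1)$-dimensional volume by the factor
\[
\Delta_n(z)=\prod_{k=1}^n\det(I+\tau_{k-1}Q_k).
\]
Taking the Wronskian of an arbitrary variation with the $n$-stable fields, we find
\begin{equation}\label{eq: dF}
\delta F_n=\mathcal L\big(\delta v+P(z)\,\delta x\big),\qquad \text{where } \mathcal L:v^\perp\to F_n(z)^\perp,\quad |\det\mathcal L|=\Delta_n(z).
\end{equation}

\subsection{The singular set}
To a covector $\omega$ at $z \in M$ we associate the Jacobi field $J_\omega$ determined by
\begin{equation}\label{eq: covector}
\omega(\delta x,\delta v)=J_\omega(0)\cdot\delta v-J_\omega'(0)\cdot\delta x\qquad\text{for }\delta x,\delta v\perp v.
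\end{equation}
Since the Wronskian is constant, transporting $\omega$ by the flow for time $t$ replaces its initial data by $(J_\omega(t),J'_\omega(t))$.

\begin{lem}\label{lem: singular}
The interior points of $M$ which are not forward regular lie on countably many smooth hypersurfaces, all of whose nonzero conormal vectors $\omega$ satisfy $J_\omega(0)\cdot J_\omega'(0)<0$. In particular, almost every point is regular.
\end{lem}
\begin{proof}
Let the first irregular collision of $z$ occur at time $t_*$. Choose a rational $t \in (0,t_*)$ later than all previous collisions. Then $\Phi_t$ is a diffeomorphism near $z$. The ray issuing from $\Phi_tz$ is either tangent to some scatterer, or meets some scatterer transversally at a point of the boundary of a second one.

For given scatterers, each of these conditions defines a smooth hypersurface; in the second case we use (T2). The differential of the defining function has the form $e\cdot\tilde J(t_*)$, where $0\neq e\perp v$ and $\tilde J(t_*)$ is the transversal displacement of the ray at the point in question. Thus the conormal has $J(t)=(t_*-t)e$ and $J'(t)=-e$, so $J(t)\cdot J'(t)<0$. Pull the hypersurface back by $\Phi_t$, and recall that $J\cdot J'$ is nondecreasing.
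\end{proof}

\section{Local stable leaves}\label{sec: leaves}
Fix $R\geq2$, and set
\[
\lambda(t)=\min\left(1,\,2e^{-at/\sqrt{R+1+t}}\right)\ \text{ for } t\geq0,\qquad\lambda(t)=1\ \text{ for }t<0.
\]
This function is nonincreasing. Applying Lemma \ref{lem: expansion} in reversed time, we see that an $n$-stable field along an orbit starting in $B_{R+1}$ satisfies
\begin{equation}\label{eq: contraction}
|J(t)|\leq\lambda(t)|J(0)|\qquad(0\leq t\leq t_n).
\end{equation}
Since $\lambda(C\sqrt R)\leq\frac12$ for a suitable $C$, and $|J|$ is convex, it follows that
\begin{equation}\label{eq: P lower}
P(z)\geq\frac1{2C\sqrt R}\ \text{ on }v^\perp,\qquad\text{provided }t_n\geq C\sqrt R.
\end{equation}

\subsection{The size of the leaves}
For $y\in \overline D$, let $\rho(y)$ be the minimum of $1$ and the distance from $y$ to the scatterers not containing it. Let $\zeta=(y,v)$ be a collision vector or an interior point, and in the latter case put $c=1$. Suppose its next collision is regular and takes place at $y'$. Let $g(\zeta)$ be the minimum of $\rho(y)$, $\rho(y')$, and the distance from the segment $[y,y']$ to the scatterers containing neither endpoint. The \emph{margin} of $\zeta$ is
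\[
b(\zeta)=\min\left(c^2,\ c\rho(y),\ g(\zeta)\right)\in(0,1].
\]

\begin{lem}\label{lem: margin}
For all $R\geq2$ and $\eta>0$, the set of points of $M_R$ with $b<\eta$ has measure at most $R^C\eta$, both for $\nu$ and for $m$.
\end{lem}
\begin{proof}
We first claim that
\begin{equation}\label{eq: area}
\operatorname{area}\{y\in\partial D\cap B_R:\rho(y)<s\}\leq R^Cs\qquad(s>0).
\end{equation}
We may assume $s \leq 1$. Consider centers $p,p'\in B_{R+3}$ at distance $\ell$, and let $\gamma=(R+3)^{-A}$. If $|y-p|=1\leq|y-p'|<1+s$, then the cosine of the angle between $y-p$ and $p'-p$ lies in an interval of length at most $3s/(2\ell)$, with right endpoint $\ell/2$. If $s<\gamma^2/10$, then by (T1) this interval stays at distance at least $\gamma/4$ from $\pm1$, so the corresponding area is at most $Cs/\gamma^2$. For larger $s$ this bound is trivial. Summing over pairs gives \eqref{eq: area}.

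The set $\{c^2<\eta\}$ has $\nu$-measure at most $R^C\eta$. So does $\{c\rho(y)<\eta\}$: apply \eqref{eq: area} with $s=\eta/c$, and note that the density of $\nu$ cancels the factor $1/c$. The same holds for $\{\rho(y)<\eta\}$ and, by invariance of $\nu$, for $\{\rho(y')<\eta\}$.

If $g<\eta \leq 1$ for any other reason, the segment comes within $\eta$ of a scatterer and the nearest point is interior. Its line then passes at distance between $1$ and $1+\eta$ from the center. For each center such lines have measure at most $C\eta$, and the line and the center determine the flight. This proves the bound for $\nu$.

An interior point with $b<\eta$ either lies within $\eta$ of a scatterer, or lies on a complete flight with $g<\eta$. The bound for $m$ now follows from the bound on the length of flights.
\end{proof}

For a forward regular $z\in M_R$, let $\zeta_0=z$, and let $\zeta_k$ be its collision vector at time $t_k$. Write $b_k=b(\zeta_k)$ and $\lambda_k=\lambda(t_k-1)$, and define
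\[
r^+(z)=\frac1{100}\inf_{k\geq0}\frac{b_k}{\lambda_k},\qquad\Gamma^+(z)=\sum_{k\geq0}(1+t_k)\lambda_kb_k^{-3}.
\]
Note that $r^+(z)\leq\rho(x)/100$ for $z=(x,v)$.

\begin{lem}\label{lem: size}
We have $m\{z\in M_R:r^+(z)<r\}\leq R^Cr$ for all $r>0$, and $\Gamma^+<\infty$ almost everywhere on $M_R$.
\end{lem}
\begin{proof}
The pair $(\zeta_k,t_k)$ determines $z$, and $dm=d\nu\,dt$. So for $f\geq0$,
\[
\int_{M_R}\sum_{k\geq1}f(\zeta_k,t_k)\,dm\leq\int_0^\infty\!\!\int_{M_{R+t}}f(\zeta,t)\,d\nu(\zeta)\,dt.
\]
Take $f$ to be the indicator of $\{b(\zeta)<100\,r\lambda(t-1)\}$. By Lemma \ref{lem: margin}, the right side is at most $100\,r\int(R+t)^C\lambda(t-1)\,dt$, which is at most $R^Cr$ after enlarging $C$. The term $k=0$ is covered by the same lemma.

Next take $f=\big((1+t)\lambda(t-1)b(\zeta)^{-3}\big)^{1/6}$. By Lemma \ref{lem: margin}, the integral of $b^{-1/2}$ over $M_{R+t}$ is at most $(R+t)^C$, so the right side is finite. Hence the sixth roots of the terms of $\Gamma^+$ are almost everywhere summable, and so are the terms.
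\end{proof}

\subsection{Construction of the leaves}
\begin{prop}\label{prop: leaves}
Let $z=(x,v)\in M_R$ be forward regular, let $0<r\leq r^+(z)$, and let $n\geq1$. There is a smooth convex function $\theta$ on the open ball $B(x,r)$, with $\theta(x)=0$, such that $V=-\nabla\theta$ is a unit vector field and $V(x)=v$. For $y\in B(x,r)$, the point $w=(y,V(y))$ satisfies:
\begin{enumerate}
\item[(i)] its first $n$ collisions are regular, $F_n(w)=F_n(z)$, $|t_n(w)-t_n(z)|\leq1$, and the Hessian of $\theta$ at $y$ is $P(w)$;
\item[(ii)] $\|P(w)\|\leq2/\rho(x)$ and $|V(y)-v|\leq2|y-x|/\rho(x)$;
\item[(iii)] $|x_w(t+\theta(y))-x_z(t)|\leq\lambda(t-1)$ for $1\leq t\leq t_n(z)-2$;
\item[(iv)] $|\log\Delta_n(w)-\log\Delta_n(z)|\leq C\,\Gamma^+(z)$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a unit vector $e$ and solve $\dot V=-P(x+se,V)e$ with $V(0)=v$, where the dot denotes $d/ds$. The equation is smooth on the open set of points whose first $n$ collisions are regular. By \eqref{eq: dF}, $F_n$ is constant along the solution, and the variation is an $n$-stable field with $|J(0)|\leq1$.

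For $0\leq k\leq n$, let $y_k(s),v_k(s),c_k(s),t_k(s)$ be the data of the $k$th collision, with $y_0(s)=x+se$ and $c_0=1$. Put $\rho_k(s)=\rho(y_k(s))$. In the bounds below, symbols without an argument refer to $s=0$. Suppose that on some initial interval of $[0,r)$ the solution exists and
\begin{equation}\label{eq: bootstrap}
c_k(s)\geq c_k/2,\qquad\rho_k(s)\geq\rho_k/2,\qquad|t_k(s)-t_k|\leq1\qquad(0\leq k\leq n).
\end{equation}
Consecutive collisions are on different scatterers, so $\tau_k(s)\geq\rho_k/2$ for $k<n$. From \eqref{eq: point time}, \eqref{eq: Riccati} and \eqref{eq: contraction} we get
\begin{equation}\label{eq: speeds}
|\dot y_k|\leq2\lambda_k/c_k,\qquad|\dot v_k|\leq2\lambda_k/\rho_k,\qquad|\dot t_k|\leq1+2\lambda_k/c_k.
\end{equation}
Also $|\dot c_k|\leq|\dot y_k|+|\dot v_k|$, and $r\lambda_k\leq b_k/100$. So the total changes of $c_k$, $\rho_k$ and $t_k$ are at most $c_k/25$, $\rho_k/50$ and $3/100$. This is a strict improvement of \eqref{eq: bootstrap}.

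Now consider the distance from $[y_k(s),y_{k+1}(s)]$, $k<n$, to a scatterer containing neither endpoint. Initially it is at least $g(\zeta_k)$. Whenever it is less than $g(\zeta_k)/2$, the nearest point of the segment is interior, and then the distance changes at rate at most $\max|J|\leq\lambda_k$. So it stays above $g(\zeta_k)/4$. Consequently, at the right end of the interval the orbit segments converge to one whose $n$ collisions are regular, and the solution can be continued. It therefore exists on $[0,r)$ and satisfies \eqref{eq: bootstrap} there.

Varying $e$ gives a smooth field $V$ on $B(x,r)$ whose graph lies in a level set of $F_n$. By \eqref{eq: dF}, $dV=-P$. As $P$ is symmetric and nonnegative, $V=-\nabla\theta$ with $\theta$ convex. This proves (i) and (ii).

For (iii), note that $\delta x\cdot v=e\cdot V=-\dot\theta$ and $|\theta|\leq 1$. Hence the position at time $t+\theta(x+se)$ has $s$-derivative $J(t+\theta)$, unless this is a collision time. The position is Lipschitz in $s$. By Fubini's theorem and \eqref{eq: contraction}, (iii) holds for almost every $t$, and by continuity it holds for all $t$.

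For (iv), put $\epsilon_k=\lambda_kb_k^{-3}$. By \eqref{eq: collision}, \eqref{eq: bootstrap} and \eqref{eq: speeds},
\[
\|P_k\|+\|\Theta_k\|\leq C/b_k,\qquad\|\dot U_k\|\leq C\lambda_k/b_k,\qquad\|\dot\Theta_k\|\leq C\epsilon_k.
\]
Hence $\|\dot Q_k\|\leq\|\dot P_k\|+C\epsilon_k$. Since $|\dot\tau_k|\leq|\dot y_k|+|\dot y_{k+1}|$ and $\lambda_{k+1}\leq\lambda_k$, we also have
\[
|\dot\tau_k|\left(\tau_k(s)^{-1}+\tau_k(s)^{-2}\right)\leq C(\epsilon_k+\epsilon_{k+1}).
\]
Differentiating \eqref{eq: Riccati} gives
\[
\dot P_k=(I+\tau_kQ_{k+1})^{-1}\dot Q_{k+1}(I+\tau_kQ_{k+1})^{-1}-\dot\tau_kP_k^2.
\]
Thus $\|\dot P_k\|\leq\|\dot Q_{k+1}\|+C(\epsilon_k+\epsilon_{k+1})$, and by backward induction $\|\dot Q_k\|\leq C\sum_{j\geq k}\epsilon_j$. Finally,
\[
\left|\frac d{ds}\log\Delta_n\right|\leq C\sum_{k=1}^n\left(\frac{|\dot\tau_{k-1}|}{\tau_{k-1}(s)}+\tau_{k-1}(s)\|\dot Q_k\|\right)\leq C\sum_{j\geq0}(1+t_j)\epsilon_j.\qedhere
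\]
\end{proof}

We denote the objects just constructed by $\theta_z^+,V_z^+,F_n^+,P^+,\Delta_n^+$. Applying the same definitions to $(x,-v)$ gives $r^-,\Gamma^-,\theta_z^-,F_n^-,P^-,\Delta_n^-$. We put $V_z^-=\nabla\theta_z^-$, so that $V^-_z(x)=v$.

\section{Joining a future to a past}\label{sec: BV}
Let $\cG$ be the class of measurable functions $G$, defined on a conull flow-invariant set $M'$ of regular points, which satisfy the hypothesis of Theorem \ref{thm: su} on $M'$ and
\[
|G|\leq1,\qquad|G(\Phi_tz)-G(z)|\leq|t|\qquad(z\in M',\ t\in\R).
\]
This class is preserved by composition with $\Phi_t$ and with time reversal.

Given $\delta>0$, put $r=C_1\sqrt R\,\delta$, where $C_1\geq1$ is a large constant depending only on $d$ and $A$. Call an interior point $z\in M_R$ \emph{good} if it is regular, $r^\pm(z)\geq r$ and $\Gamma^\pm(z)<\infty$. If good points exist, then $\delta\leq r\leq1/100$.

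\begin{prop}\label{prop: Hopf}
Let $G\in\cG$. For almost every pair of good points $z=(x,v)$, $z'=(x',v')$ with $|x-x'|<\delta^2$ and $|v-v'|<\delta$, we have $|G(z)-G(z')|\leq2r$.
\end{prop}
\begin{proof}
Up to a null set, these pairs are covered by countably many sets $K\times K$ of the following kind. The set $K$ is compact and consists of good points, $\Gamma^\pm$ are bounded on $K$, and for some $(x_0,v_0)$ all points of $K$ satisfy $|x-x_0|\leq2\delta^2$ and $|v-v_0|\leq2\delta$. Fix such a $K$. By Dini's theorem $t_n\to\infty$ uniformly on $K$, in both directions of time. So for large $n$, \eqref{eq: P lower} applies at all points of the leaves used below.

\smallskip\noindent\textbf{Step 1: intersecting the leaves.}
Let $\Sigma$ be the closed disc of radius $r/2$ about $x_0$ in the hyperplane $x_0+v_0^\perp$. For $z\in K$ we have $\Sigma\subset B(x,r)$. By Proposition \ref{prop: leaves}(ii), $|V_z^\pm-v_0|\leq1/10$ on $\Sigma$, and $|V_z^\pm(x_0)-v_0|\leq3\delta$.

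We identify an oriented line crossing $\Sigma$ in a direction within $1/10$ of $v_0$ with the phase point at which it crosses. The measure on such lines is $dq\,dp$, where $q\in\Sigma$ and $p$ is the projection of the direction to $v_0^\perp$. Let $\ell(z)$ be the line through $z$, and let $W^\pm(z)$ be the graph of $V_z^\pm$ over $\Sigma$. Both graphs contain $\ell(z)$. Two graphs with the same sign which meet must coincide, since they solve the same differential equation over $\Sigma$. In particular $W^\pm(z)$ depends only on $\ell(z)$.

For $z,z'\in K$, the points of $W^+(z)\cap W^-(z')$ correspond to the critical points of $\theta_z^++\theta_{z'}^-$ restricted to $\Sigma$. This function has gradient at most $6\delta$ at $x_0$, and Hessian at least $1/(C\sqrt R)$ by \eqref{eq: P lower}. If $C_1$ is large, it has exactly one critical point, in the interior of $\Sigma$. So we may define $w_n$ and $w_n'$ by
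\[
\{w_n\}=W^+(z)\cap W^-(z'),\qquad\{w_n'\}=W^+(z')\cap W^-(z).
\]

\smallskip\noindent\textbf{Step 2: the distribution of $w_n$.}
The map $\iota_n(\ell(z),\ell(z'))=(w_n,w_n')$ is continuous on $\ell(K)^2$. It is injective: $\ell(z)$ is the unique common point of the graph $W^+$ through $w_n$ and the graph $W^-$ through $w_n'$, and similarly for $\ell(z')$.

By \eqref{eq: dF}, the map $\Psi=(F_n^+,F_n^-)$ from lines to $\Sp\times\Sp$ has Jacobian
\[
\mathcal J=\Delta_n^+\,\Delta_n^-\,\det\big((P^++P^-)|_{v^\perp}\big).
\]
The last factor is bounded above and below, independently of $n$, at each of the four lines $\ell=\ell(z)$, $\ell'=\ell(z')$, $w_n$, $w_n'$. This follows from \eqref{eq: P lower} and Proposition \ref{prop: leaves}(ii). We have
\[
\Psi(w_n)=\big(F_n^+(\ell),F_n^-(\ell')\big),\qquad\Psi(w_n')=\big(F_n^+(\ell'),F_n^-(\ell)\big).
\]
So $\iota_n$ is locally the restriction of a diffeomorphism with Jacobian
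\[
\frac{\mathcal J(\ell)\,\mathcal J(\ell')}{\mathcal J(w_n)\,\mathcal J(w_n')}.
\]
Each factor $\Delta_n^\pm$ in the numerator is matched by a factor in the denominator evaluated on the same graph $W^\pm$. By Proposition \ref{prop: leaves}(iv), the Jacobian is bounded below independently of $n$. Since $\iota_n$ is injective and its image lies in a fixed bounded set, the image of $m\times m$ on $K\times K$ under $(z,z')\mapsto w_n$ is at most a constant times $dq\,dp$. The constant does not depend on $n$.

\smallskip\noindent\textbf{Step 3: passing to the limit.}
Let $q_n$ be the position of $w_n$, and push $m\times m$ on $K \times K$ forward by
\[
(z,z')\mapsto\big(z,\,z',\,w_n,\,\theta_z^+(q_n),\,\theta_{z'}^-(q_n)\big).
\]
These measures live on a fixed compact set. Take a weak limit along a subsequence, and denote the coordinates by $(z,z',w,s^+,s^-)$. The marginal of $(z,z')$ is unchanged, and $|s^\pm|\leq r$. By Step 2 the marginal of $w$ is absolutely continuous. As $M'$ is conull and flow-invariant, $z$, $z'$ and $w$ belong to $M'$ almost surely.

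The position at a given time is continuous in the time and the initial condition at regular points. So Proposition \ref{prop: leaves}(iii) passes to the limit, first for rational $t$ and then for all $t\geq1$:
\[
|x_w(t+s^+)-x_z(t)|\leq\lambda(t-1),\qquad|x_w(-t-s^-)-x_{z'}(-t)|\leq\lambda(t-1).
\]
Hence $G(z)=G(\Phi_{s^+}w)$ and $G(z')=G(\Phi_{-s^-}w)$ almost surely. These two values differ by at most $2r$.
\end{proof}

\begin{cor}\label{cor: BV}
Every $G\in\cG$ has locally bounded variation in the interior of $M$. Its derivative in the velocity variable satisfies
\begin{equation}\label{eq: variation}
|\nabla_vG|(M_R)\leq R^C\qquad(R\geq2),
\end{equation}
where $C$ does not depend on $G$.
\end{cor}
\begin{proof}
Extend $G$ by zero to $\R^d\times\Sp$. Let $k_\delta(z,z')$ be the product of a standard mollifier in $x-x'$ at scale $\delta^2$ and a rotation-invariant mollifier on $\Sp$ at scale $\delta$. Put $G_\delta(z)=\int k_\delta(z,z')G(z')\,dm(z')$. Then
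\[
\nabla_vG_\delta(z)=\int\nabla_vk_\delta(z,z')\,\big(G(z')-G(z)\big)\,dm(z'),
\]
and $|\nabla_vk_\delta|$ has integral at most $C/\delta$ in either variable.

Apply Proposition \ref{prop: Hopf} with $R+1$ in place of $R$. If $z$ is good, then $\rho(x)>\delta^2$, so the relevant points $z'$ lie in $M$. By Lemma \ref{lem: size}, the points which are not good have measure at most $R^Cr$. Therefore
\[
\int_{M_R}|\nabla_vG_\delta|\,dm\leq\frac C\delta\left(r\,m(M_R)+R^Cr\right).
\]
Since $r/\delta\leq C\sqrt R$, letting $\delta\to0$ and using lower semicontinuity of the variation gives \eqref{eq: variation}.

Near an interior point, and for small fixed $t>0$, we have $G\circ\Phi_t(x,v)=G(x+tv,v)$. Thus
\[
\nabla_v(G\circ\Phi_t)=(\nabla_vG+t\nabla_x^\perp G)\circ\Phi_t
\]
in the sense of distributions, where $\nabla^\perp_x$ is the component orthogonal to $v$. As $G\circ\Phi_t\in\cG$, it follows that $\nabla_x^\perp G$ is locally a measure. The remaining derivative $v\cdot\nabla_xG$ is bounded by $1$.
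\end{proof}

\section{Functions constant along stable and unstable leaves}\label{sec: su}
We need one fact about functions of bounded variation \cite[Thm.~3.77]{AFP}. Write the derivative in polar form as $DG=\omega\,|DG|$. Then on any $C^1$ hypersurface, $\omega$ is conormal to the hypersurface at $|DG|$-almost every point.

\begin{proof}[Proof of Theorem \ref{thm: su}]
Assume first that $G\in\cG$. Let $J_z$ be the Jacobi field associated with $\omega(z)$ by \eqref{eq: covector}. Fix $R \geq 2$, and let
\[
E=\{z\in M_R \text{ interior}:\ J_z\not\equiv0,\ J_z(0)\cdot J_z'(0)\geq0\}.
\]
By Lemma \ref{lem: singular} and the fact just quoted, $|DG|$-almost every point of $E$ is forward regular. Each such point has countably many collision times. By Fubini's theorem we can choose $T_i\to\infty$ such that, for $|DG|$-almost every $z\in E$, no $T_i$ is a collision time of $z$.

Let $T=T_i$. On the open set of points which have regular collisions during $[0,T]$, and no collision at time $T$, the map $\Phi_T$ is a volume-preserving diffeomorphism onto its image. It carries $DG$ to $D(G\circ\Phi_{-T})$. By \eqref{eq: covector}, the velocity component of the transported covector is $J_z(T)$. Applying Corollary \ref{cor: BV} to $G\circ\Phi_{-T}\in\cG$, we get
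\begin{equation}\label{eq: upper}
\int_E|J_z(T)|\,d|DG|(z)\leq|\nabla_v(G\circ\Phi_{-T})|(M_{R+T})\leq(R+T)^C.
\end{equation}
On the other hand, let $z\in E$ be forward regular. Then $J_z(1)\neq0$, and by Lemma \ref{lem: expansion},
\[
|J_z(T)|\geq\tfrac12e^{a(T-1)/\sqrt{R+T}}|J_z(1)|.
\]
Dividing \eqref{eq: upper} by $(R+T)^C$ and using Fatou's lemma, we conclude that $|DG|(E)=0$.

Time reversal gives the same conclusion for the points with $J_z\not\equiv 0$ and $J_z(0)\cdot J_z'(0)\leq0$. So $J_z\equiv0$ for $|DG|$-almost every $z$, that is, $\nabla_vG=0$ and $\nabla_x^\perp G=0$. The first equation says that $G$ depends only on $x$. The second then says that its gradient is parallel to every $v$, and so it vanishes. Since $D$ is connected, $G$ is constant.

Now let $G$ and $M'$ be as in the theorem. For $\psi\in C_c^\infty(\R)$, put $G_\psi=\int\psi(s)\,G\circ\Phi_s\,ds$. The regular points $z$ such that $\Phi_sz\in M'$ for almost every $s$ form a conull flow-invariant set. On this set, a nonzero multiple of $G_\psi$ belongs to $\cG$. So $G_\psi$ is constant, and we let $\psi$ run through an approximate identity.
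\end{proof}

\section{A zero-one law}\label{sec: tails}
From now on $\Pi$ is as in Theorem \ref{thm: general}, with law $\mathbf P$, and $D$ is the unbounded component. Let $X$ be the space of pairs $(\Pi,z)$ with $z\in D(\Pi)\times\Sp$, equipped with the measure $\tilde m=\mathbf P(d\Pi)\,m(dz)$. The flow $\Phi_t$ and the translations of $\R^d$ act on $X$, commute, and preserve $\tilde m$.

Choose $\alpha>0$ so that $\Lambda=\alpha\Z^d$ acts ergodically on $\mathbf P$. This is possible because the $\R^d$-action has countably many eigenvalues, and we need only that no nonzero one lies in $\alpha^{-1}\Z^d$. On $X/\Lambda$ the measure $\tilde m$ induces a finite flow-invariant measure, which we normalize to a probability measure $\bar\mu$. The map $(\Pi,x,v)\mapsto(\Pi-x,v)$ exhibits $(\Omega,\mu,T_t)$ as a factor of $(X/\Lambda,\bar\mu,\Phi_t)$.

Fix $j\geq0$ and put $\vre=2^{-j}\alpha$. For $n\in\Z$, define $Y_n\in\vre\Z^d$ by $x_z(n\vre)\in Y_n+[0,\vre)^d$. For $I\subset\Z$, let $\cB_I$ be the $\sigma$-algebra on $X$ generated by $\Pi$ and $(Y_n)_{n\in I}$. We identify $\sigma$-algebras which agree modulo null sets, and set
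\[
\cT^+=\bigcap_n\cB_{\geq n},\qquad\cT^-=\bigcap_n\cB_{\leq-n}.
\]
Both are preserved by $\Lambda$ and by $\Phi_\vre$, although their elements need not be invariant sets.

\begin{lem}\label{lem: tails}
$\cT^+=\cT^-$.
\end{lem}
\begin{proof}
Let $\cA$ be a $\sigma$-algebra preserved by $\Lambda$ and containing some $\cB_{\{k\}}$. Let $\cA^\Lambda$ be its subalgebra of invariant sets, regarded as a $\sigma$-algebra on $X/\Lambda$. The fundamental domain $\{Y_k\in[0,\alpha)^d\}$ belongs to $\cA$, so $\cA^\Lambda$ can be identified with the restriction of $\cA$ to this domain. Hence $\cA\mapsto\cA^\Lambda$ commutes with increasing limits and with adjoining invariant functions. For an invariant function $\xi$ with finitely many values, write $H(\xi\mid\cA)$ for the conditional entropy $H_{\bar\mu}(\xi\mid\cA^\Lambda)$. The usual rules for conditional entropy then apply.

The increments $\xi_n=Y_n-Y_{n-1}$ are invariant and take finitely many values. Write $\xi_1^n=(\xi_1,\dots,\xi_n)$, and put
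\[
h=H(\xi_1\mid\cB_{\leq0}),\qquad h_*=H(\xi_1\mid\cB_{\leq0}\vee\cT^+),\qquad\bar h=H(\xi_0\mid\cB_{\geq0}).
\]
By the chain rule, stationarity and martingale convergence,
\begin{align*}
H(\xi_1^n\mid\cB_{\{0\}})&=nh+o(n),&H(\xi_1^n\mid\cB_{\{0\}}\vee\cT^+)&=nh_*+o(n),\\
H(\xi_1^n\mid\cB_{\{n\}})&=n\bar h+o(n),&H(\xi_1^n\mid\cB_{\geq n})&=n\bar h.
\end{align*}
The displacement $Z_n=Y_n-Y_0$ takes $O(n^d)$ values, so conditioning on it changes an entropy by $O(\log n)$. Since $\cB_{\{0\}}\vee\sigma(Z_n)=\cB_{\{n\}}\vee\sigma(Z_n)$, we get $h=\bar h$. Since $\cB_{\{0\}}\vee\cT^+\subset\cB_{\geq n}\vee\sigma(Z_n)$, we get $h_*\geq\bar h$. Clearly $h_*\leq h$, so $h_*=h$. Thus for all $n$,
\[
H(\xi_1^n\mid\cB_{\leq0}\vee\cT^+)=nh=H(\xi_1^n\mid\cB_{\leq0}).
\]
This says that, given $\cB_{\leq0}^\Lambda$, the sequence $(\xi_k)_{k\geq1}$ is independent of $(\cB_{\leq0}\vee\cT^+)^\Lambda$. But the latter $\sigma$-algebra is contained in the one generated by $\cB_{\leq0}^\Lambda$ and this sequence. It therefore equals $\cB_{\leq0}^\Lambda$. Restricting to fundamental domains gives $\cT^+\subset\cB_{\leq0}$, and applying powers of $\Phi_\vre$ gives $\cT^+\subset\cT^-$. The opposite inclusion follows by time reversal.
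\end{proof}

\begin{prop}\label{prop: tail}
For every $j$, we have $\cT^+=\cT^-=\sigma(\Pi)$.
\end{prop}
\begin{proof}
Let $E\in\cT^+$. By Lemma \ref{lem: tails}, $E$ agrees almost everywhere with a set $E^+$ lying in every $\cB_{\geq n}$, and with a set $E^-$ lying in every $\cB_{\leq-n}$, without completion.

By invariance of $\bar\mu$, the probability that $x_z(n\vre)$ is within $|n|^{-3/2}$ of a face of the grid $\vre\Z^d$ is $O(|n|^{-3/2})$. So almost everywhere this happens for only finitely many $n$. For almost every $\Pi$, let $M'$ be the conull set of regular points with this property at which the indicators of $E$, $E^+$ and $E^-$ agree.

Suppose $z,w\in M'$ and $|x_z(t)-x_w(t)|=O(t^{-2})$ as $t\to+\infty$. Then $Y_n(z)=Y_n(w)$ for all large $n$, so $E^+$ contains both points or neither. The same holds for $E^-$ and $t\to-\infty$. By Theorem \ref{thm: su}, $1_E(\Pi,\cdot)$ is constant almost everywhere.
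\end{proof}

\section{Proof of the main result}\label{sec: main}
Recall that an automorphism is Kolmogorov if it has a stationary increasing sequence of $\sigma$-algebras which generates and has trivial intersection. Equivalently, its Pinsker factor is trivial, and the property passes to powers, factors and inverse limits \cite{RS}. A flow is Kolmogorov as soon as one of its time-$t$ maps is \cite{Ru}. It is then mixing of all orders and has countable Lebesgue spectrum \cite{CFS}.

\begin{proof}[Proof of Theorem \ref{thm: general}]
By Proposition \ref{prop: tail} and the choice of $\Lambda$,
\begin{equation}\label{eq: trivial}
\bigcap_n\cB^\Lambda_{\leq-n}\ \text{ is trivial.}
\end{equation}
So $\Phi_\vre$, and hence its power $\Phi_\alpha$, is Kolmogorov on the factor $\cB_\Z^\Lambda$. As $j\to\infty$, the $\sigma$-algebras $\cB_{\leq0}$ increase to the full $\sigma$-algebra of $X$, since they determine the position at a dense set of negative times. Hence $\Phi_\alpha$ is Kolmogorov on $X/\Lambda$, and so is its factor $T_\alpha$. This is the conclusion of Theorem \ref{thm: K}.

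For Theorem \ref{thm: quenched}(1) we use a duality argument, as in Lin's criterion for exactness \cite{Lin}. Let $g\in L^1(\tilde m)$ satisfy $\int g(\Pi,z)\,dm(z)=0$ for almost every $\Pi$. Let $d_n(g,\Pi)$ be the total variation norm of the image of the signed measure $g(\Pi,\cdot)\,m$ under $z\mapsto(Y_k)_{k\geq n}$. It is nonincreasing in $n$, and
\[
\int d_n(g,\Pi)\,d\mathbf P=\int f_n\,g\,d\tilde m
\]
for some $\cB_{\geq n}$-measurable $f_n$ with $|f_n|\leq1$. Any weak-$*$ limit point of $(f_n)$ is $\cT^+$-measurable. By Proposition \ref{prop: tail} it is a function of $\Pi$, so its integral against $g$ vanishes. Hence $d_n(g,\Pi)\to0$ almost surely.

Apply this, for every $j$, to the differences of the normalized indicators of $O\cap M$ and $O'\cap M$, where $O,O'$ run through a countable base of bounded open subsets of $\R^d\times\Sp$, closed under finite unions. We take the difference to be zero if either set is empty. For each $\Pi$ these functions span a dense subspace of the functions of integral zero in $L^1(m)$. Also $d_n$ is a seminorm bounded by the $L^1$ norm. So for almost every $\Pi$, we have $d_n(\varphi-\varphi',\Pi)\to0$ for all $j$ and all probability densities $\varphi,\varphi'$. Since $|x_z(t)-Y_{\lfloor t/\vre\rfloor}|\leq(1+\sqrt d)\vre$ and $\vre$ is arbitrarily small, (1) follows.

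For (2), regard $f$ as a $\Lambda$-invariant function on $X$, and assume $\int f\,d\mu=0$. By \eqref{eq: trivial} and the reverse martingale theorem,
\[
\big\|\mathbf E(f\circ\Phi_t\mid\cB^\Lambda_{\leq0})\big\|_{L^1(\bar\mu)}\longrightarrow0
\]
as $t\to\infty$ along multiples of $\vre$. The family $\{f\circ\Phi_s:0\leq s\leq\vre\}$ is compact in $L^1(\bar\mu)$, so the same holds as $t\to\infty$ through all real values. It follows that
\begin{equation}\label{eq: quenched}
\int\left|\int_Mf(\Phi_t(\Pi,z))\,\varphi(\Pi,z)\,dm(z)\right|d\mathbf P(\Pi)\longrightarrow0
\end{equation}
whenever $\varphi$ is bounded, $\cB_{\leq0}$-measurable, and supported where $Y_0$ lies in a fixed finite set. As $j$ varies, such functions are dense in $L^1(\tilde m)$. So \eqref{eq: quenched} holds for all $\varphi\in L^1(\tilde m)$, which gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: trapping}]
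Since $\int v\,d\mu=0$, the ergodic theorem gives $x_z(t)/t\to0$ almost everywhere. For an integer $R$, consider the event that $|Y_n|\leq R$ for all large $n$. By Proposition \ref{prop: tail}, for almost every $\Pi$ it is null or conull in $M$. Its measure is finite, by Fatou's lemma and the invariance of $m$. But $m(M)=\infty$ almost surely, since $D$ has positive density by the ergodic theorem. So the event is null.
\end{proof}

\section{Checking the conditions for the Poisson process}\label{sec: Poisson}
The Poisson process is stationary and ergodic, and the unbounded component is unique by \cite{MR}. So Theorems \ref{thm: K} and \ref{thm: quenched} follow from Theorem \ref{thm: general} and the following statement.

\begin{prop}
A Poisson process of constant positive intensity is almost surely tempered.
\end{prop}
\begin{proof}
The expected number of pairs in $B_R$ violating (T1) is $O(R^{d-A})$. Take $A=d+2$ and apply the Borel--Cantelli lemma over integers $R$. Almost surely no two points are at distance $2$, so after increasing $A$ by a random amount, (T1) holds for all real $R\geq2$.

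Almost surely, for $2\leq k\leq d+1$, any $k$ points of $\Pi$ are affinely independent, and their circumradius within their affine hull is not $1$. Suppose $y$ is at distance $1$ from $k$ such points $p_i$, and the vectors $y-p_i$ are linearly dependent. Then $y$ lies in the affine hull of the $p_i$, so their circumradius is $1$, a contradiction. In particular no $y$ is at distance $1$ from $d+1$ points. This gives (T2).

For (T3), consider the segments of length at least $\sqrt R/2$ with both endpoints in $B_{3R}\cap(8\sqrt d)^{-1}\Z^d$. Their number is polynomial in $R$. The probability that the $\frac14$-neighborhood of a given one misses $\Pi$ is at most $e^{-\kappa\sqrt R}$, for some $\kappa>0$. By the Borel--Cantelli lemma, almost surely for all large integers $R$, every segment of length $\sqrt R$ starting in $B_R$ passes within $\frac12$ of $\Pi$. Increasing $A$ once more gives (T3).
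\end{proof}

\end{document}
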